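\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sp}{\mathbb S^{N-1}}
\newcommand{\PP}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\m}{\mathfrak m}
\newcommand{\cG}{\mathcal G}
\newcommand{\cC}{\mathcal C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\dist}{\operatorname{dist}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{\bf On the existence of a deterministic speed\\ for bistable fronts in random domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

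\begin{document}
\maketitle

\begin{abstract}
\noindent We study bistable reaction-diffusion equations with no-flux boundary conditions in uniformly smooth random domains of $\R^N$. The law of the domain is only assumed to be stationary with a finite range of dependence. We prove that the leading edge of every front-like solution advances at a deterministic speed, which is a Lipschitz function of the direction. The result holds in every dimension and needs no assumption against blocking: the domain may contain pockets that are never invaded and walls that stop the front. The reaction may be random as well. We also determine the asymptotic shape of V-shaped, conical and pyramidal solutions.
\end{abstract}

\tableofcontents

\section{Introduction and main results}

The subject of this paper is the speed of propagation of the solutions of
\begin{equation}\label{eq}
\left\{\begin{array}{rcll}
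u_t&=&\Delta u+f(x,u),& t>0,\ x\in\Omega,\\[2pt]
u_\nu&=&0,& t>0,\ x\in\partial\Omega,
\end{array}\right.
\end{equation}
in an open set $\Omega\subset\R^N$, $N\ge2$, which is chosen at random. The vector $\nu$ is the outward unit normal, and all solutions take values in $[0,1]$. In the model case, $f=u(1-u)(u-\theta)$ with $0<\theta<1/2$, and $\Omega$ is the complement of a family of randomly placed obstacles. Without obstacles, the state $1$ invades the state $0$ through a planar front with a speed $c_f>0$, see \cite{FM}. We ask whether a speed still exists when the obstacles have a positive density.

Fix $M\ge1$, $\gamma\in(0,1)$, $\rho_0>0$ and two functions $f^\pm\in C^1([0,1])$ such that
\begin{equation}\label{fpm}
f^\pm(0)=f^\pm(1)=0,\quad (f^+)'(0)<0,\quad (f^-)'(1)<0,\quad \int_s^1f^->0\ \text{ for all }s\in[0,1).
\end{equation}
A pair $\m=(\Omega,f)$ is called an \emph{admissible medium} if the following two conditions hold.
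\begin{itemize}
\item The set $\Omega$ is open and uniformly smooth: for each $y\in\partial\Omega$, the set $\Omega\cap B(y,\rho_0)$ is, in suitable orthonormal coordinates, the part of $B(y,\rho_0)$ lying above the graph of a function whose $C^{2,\gamma}$ norm is at most $M$. It need not be connected.
\item The functions $f$ and $f_s$ have norm at most $M$ in $C^{0,\gamma}(\R^N\times[0,1])$, and $f^-(s)\le f(x,s)\le f^+(s)$ for all $(x,s)$.
\end{itemize}
Let $\theta_1$ be the smallest zero of $f^+$ in $(0,1)$, and $\theta_2\ge\theta_1$ the largest zero of $f^-$ in $(0,1)$. Every reaction $f=f(s)$ considered by Guo, Hamel and Sheng \cite{GHS} is allowed, with $f^\pm=f$. In the model case, $\theta_1=\theta_2=\theta$.

\subsection{Mean speeds, blocking and random media}

Transition fronts and their global mean speed were defined by Berestycki and Hamel \cite{BH}. For homogeneous bistable reactions in $\R^N$, Hamel \cite{H} proved that every transition front has mean speed $c_f$. The same value was found in \cite{GHS} for exterior domains and for domains with cylindrical branches, under conditions of complete propagation. In these domains the front meets a non-trivial geometry only in a compact set.

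Conditions of that kind are restrictive, because the geometry alone can stop a bistable front. An obstacle may enclose a pocket which is never invaded \cite{BHM}, an abrupt widening may block a channel \cite{BBC}, and a periodic domain may block the invasion \cite{DR}. Even in periodic media, a single front connecting $0$ and $1$ may fail to exist and be replaced by a stack of fronts with different speeds \cite{GR,Z}. In a random domain, any such arrangement with positive probability occurs infinitely often. One can then expect neither a bounded width nor convergence to $1$ behind the front. The quantity that remains meaningful is the speed of the leading edge, that is, of the boundary of the region where $u$ stays close to $0$.

In one-dimensional random media, deterministic speeds for reactions that are not of Fisher-KPP type were obtained by Nolen and Ryzhik \cite{NR}. In higher dimensions, the closest results concern ignition reactions in $\R^N$. Lin and Zlato\v s \cite{LZ} treated isotropic media, and Zhang and Zlato\v s \cite{ZZ} media with a finite range of dependence, for $N\le3$ or under a priori hypotheses on the dynamics. The latter work builds on the method of Armstrong and Cardaliaguet \cite{AC} for Hamilton-Jacobi equations and forced mean curvature flow. For geometric motions we also refer to Feldman \cite{F} and to Fischer and Ingmanns \cite{FI1,FI2}, who allow obstacles. These homogenization results deal with regimes in which the front is known to advance at a positive rate. We know of no published result on the existence of a deterministic speed for bistable equations in general random media of dimension $N\ge2$, even when $\Omega=\R^N$.

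\subsection{Existence of the speed}

By a \emph{random medium} we mean a random admissible medium $\m=(\Omega,f)$, with $\Omega\ne\emptyset$ almost surely, such that
\begin{equation}\label{law}
\left\{\begin{array}{l}
\text{the law of $\m$ is invariant under the translations of $\Z^N$,}\\[2pt]
\text{the restrictions of $\m$ to any two sets at distance at least $r_0$ are independent,}
\end{array}\right.
\end{equation}
for some $r_0>0$. Examples include obstacles of random shapes placed independently in the cells of a lattice, smooth thickenings of Bernoulli percolation with any parameter, all periodic domains, and the whole space with a random reaction.

\subsubsection*{Front-like initial conditions}

An initial condition $u_0:\R^N\to[0,1]$ is \emph{front-like in the direction} $e\in\Sp$ if
\begin{equation}\label{frontlike}
\liminf_{x\cdot e\to-\infty}u_0(x)>\theta_2\quad\text{and}\quad\limsup_{x\cdot e\to+\infty}u_0(x)<\theta_1,
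\end{equation}
uniformly in the directions orthogonal to $e$. The following theorem is our main result.

\begin{theorem}\label{th1}
For every random medium there is a deterministic Lipschitz function $c:\Sp\to[0,+\infty)$ with the following properties. Let $e\in\Sp$, and let $u$ be the solution of \eqref{eq} with an initial condition satisfying \eqref{frontlike}.
\begin{itemize}
\item[\rm(i)] Almost surely, for all $a>c(e)$ and $R>0$,
\[
\sup\big\{u(t,x):\ x\in\overline\Omega,\ x\cdot e\ge at,\ |x|\le Rt\big\}\to0\quad\text{as }t\to+\infty .
\]
\item[\rm(ii)] For every $y\in\R^N$ with $y\cdot e\le c(e)$, every $\delta>0$ and every $\alpha\in(0,\theta_1)$,
\[
\PP\big(u(t,x)\ge\alpha\ \text{ for some }x\in\overline\Omega\cap B(ty,\delta t)\big)\to1\quad\text{as }t\to+\infty .
\]
\end{itemize}
The exceptional event in {\rm(i)} does not depend on $e$ or on the initial condition.
\end{theorem}

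In other words, the rescaled invaded region $t^{-1}\{x\in\overline\Omega:u(t,x)\ge\alpha\}$ converges in probability, locally in the Hausdorff sense, to the half-space $\{y\cdot e\le c(e)\}$. No smallness of the disorder, no isotropy and no lower bound on the propagation is assumed. In particular, the theorem applies at the threshold between blocking and propagation.

\begin{remark}
Both cases $c(e)=0$ and $c(e)>0$ occur. The first one holds in a thickened subcritical percolation, and in the blocking periodic domains of \cite{DR}. The second one holds for the reactions of \cite{GHS} as soon as $\Omega$ contains a wide enough straight cylinder parallel to $e$, by iterating \cite[Lemma~5.2]{BHM}. The obstacles outside such cylinders are arbitrary and may enclose the pockets of \cite{BHM}. One should therefore not expect $u$ to be close to $1$ in the whole region behind the leading edge.
\end{remark}

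\subsubsection*{V-shaped, conical and pyramidal initial conditions}

Let $\cC\ne\R^N$ be a closed convex cone with non-empty interior, and set
\[
\cN=\{e\in\Sp:\ x\cdot e\ge0\text{ for all }x\in\cC\},\qquad
\cC^\sharp=\{y\in\R^N:\ y\cdot e\ge c(e)\text{ for all }e\in\cN\}.
\]

\begin{theorem}\label{th2}
In a random medium, let $u$ be a solution of \eqref{eq} whose initial condition satisfies
\[
\liminf_{\dist(x,\cC)\to+\infty}u_0(x)>\theta_2\quad\text{and}\quad\limsup_{\dist(x,\R^N\setminus\cC)\to+\infty}u_0(x)<\theta_1 .
\]
Then, almost surely, $\sup_{\overline\Omega\cap t\cK}u(t,\cdot)\to0$ as $t\to+\infty$ for every compact subset $\cK$ of the interior of $\cC^\sharp$. For every $y$ outside the interior of $\cC^\sharp$, the conclusion of Theorem~{\rm\ref{th1}\,(ii)} holds.
\end{theorem}

\subsubsection*{The method, and a conjecture}

The usual approach compares the solution from below with a fresh solution started at a later time. This is not available here, since we know nothing about the state left behind the front. We restart only from above, by filling the region behind the leading edge. Together with a path-counting argument, which is classical in first-passage percolation \cite{Ke}, this gives a natural upper speed $c(e)$.

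The main point is that this speed is attained. Suppose that the front were slower than $c(e)$ with a probability bounded from below along a sequence of scales. Space would then contain slow regions at all these scales. We trace the leading edge backward in time, and whenever we stand in a slow region we jump at the scale of that region. The resulting path is Lipschitz, hence nearly straight at one of the scales, and it cannot avoid the slow regions of that scale. This improves the upper speed, a contradiction. That curves which avoid holes at all scales cannot be Lipschitz is known from the work of Chayes \cite{Ch} on fractal percolation and of Aizenman and Burchard \cite{AB} on random curves. Lemma~\ref{paths} is a version of that principle suited to our purpose.

Restarting produces exponentially small errors, which a bistable equation might amplify. We exclude this by showing that suitable time-increasing solutions amplify perturbations at most subexponentially, uniformly in the medium (Proposition~\ref{stab}).

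Our proof gives the lower bound in probability only, and it gives no lower bound for compactly supported initial conditions. We leave open the following statement.

\begin{conjecture}
Almost surely, the event in Theorem~{\rm\ref{th1}\,(ii)} holds for all large $t$.
\end{conjecture}

\noindent{\bf Outline of the paper.} Section~\ref{sec2} contains the deterministic estimates. In Section~\ref{sec3} we define $c(e)$ and prove the two probabilistic estimates which characterize it. Theorems~\ref{th1} and~\ref{th2} are proved in Section~\ref{sec4}.

\section{Estimates in arbitrary admissible media}\label{sec2}

No constant in this section depends on the medium. Sets on which a solution is evaluated are tacitly intersected with $\overline\Omega$. Initial conditions are measurable. Sub- and super-solutions are meant in the weak sense, which includes the boundary inequality. We set $f(x,s)=f_s(x,1)(s-1)$ for $s>1$. We use the comparison principle and the standard local estimates up to the boundary (Schauder estimates, local boundedness, Harnack inequality), see \cite{Li}. They are uniform over admissible media.

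Since $f_s(x,0)\le(f^+)'(0)<0$, we can fix $\eta_0>0$ such that
\begin{equation}\label{eta0}
2\eta_0<\theta_1,\qquad 1-\eta_0>\theta_2,\qquad f_s<0\ \text{ in }\R^N\times[0,\eta_0].
\end{equation}

\subsection{Key-lemmas}

The first lemma expresses that information travels at a finite speed, up to exponentially small errors.

\begin{lemma}\label{local}
There are $K\ge1$ and $C_0\ge1$ such that the following holds for all $t>0$ and $x_0\in\overline\Omega$, with $B=B(x_0,2Kt)$.
\begin{itemize}
\item[\rm(i)] If $\underline u$ and $\overline u$ are a sub- and a super-solution in $(0,t]\times B$, with values in $[0,1]$ and with $\underline u(0,\cdot)\le\overline u(0,\cdot)$ in $B$, then $\underline u(t,x_0)\le\overline u(t,x_0)+C_0e^{-Kt}$.
\item[\rm(ii)] For $0<\alpha<\theta_1$ and $\theta_2<\beta<1$ there is $\mu=\mu(\alpha,\beta)>0$ such that every solution satisfies
\begin{align*}
u(0,\cdot)\le\alpha\text{ in }B\quad&\Longrightarrow\quad u(t,x_0)\le C_0e^{-\mu t},\\
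u(0,\cdot)\ge\beta\text{ in }B\quad&\Longrightarrow\quad u(t,x_0)\ge1-C_0e^{-\mu t}.
\end{align*}
\end{itemize}
\end{lemma}

\begin{proof}
Truncating the distance to $\partial\Omega$ gives a function $h\ge0$, bounded in $C^2(\overline\Omega)$, with $h_\nu=1$ on $\partial\Omega$. Set
\[
W(\tau,x)=\exp\Big(K\tau+\sqrt{1+|x-x_0|^2}+h(x)-2Kt\Big).
\]
Then $W_\nu\ge0$ on $\partial\Omega$, $W>1$ on $\partial B$, and $W_\tau-\Delta W\ge MW$ if $K$ is large. Hence $\underline u-\overline u\le W$ in $(0,t]\times B$, which gives (i). For small $\mu\in(0,1)$, the function $\alpha e^{-\mu t}$ is a super-solution and $1-(1-\beta)e^{-\mu t}$ is a sub-solution. So (ii) follows from (i), after increasing $C_0$.
\end{proof}

Next we construct time-increasing solutions. As in \cite{GHS}, we start from compactly supported sub-solutions obtained by minimizing an energy. Here their supports are allowed to meet $\partial\Omega$.

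\begin{lemma}\label{incr}
There are $\sigma>0$, $R_0>0$ and $\beta_0\in(0,1)$ such that, for all $e\in\Sp$ and $b\in\R$, there is a solution $U=U_{e,b}$ of \eqref{eq} with
\[
U(0,\cdot)\le\beta_0,\qquad U(0,\cdot)\ge1-\eta_0\ \text{ in }\{x\cdot e\le b\},\qquad U(0,\cdot)=0\ \text{ in }\{x\cdot e\ge b+R_0\},
\]
and
\begin{equation}\label{Ut}
U_t\ge\sigma e^{-2Mt}\,U\quad\text{in }(0,+\infty)\times\overline\Omega .
\end{equation}
\end{lemma}

\begin{proof}
{\it Step 1: compactly supported sub-solutions.} Let $g(s)=f^-(s)-\sigma s$. By \eqref{fpm}, if $\sigma>0$ is small, then $g$ has a simple zero $\beta_0\in(1-\eta_0/2,1)$ and the function $F(s)=\int_s^{\beta_0}g$ satisfies
\begin{equation}\label{quad}
C^{-1}(\beta_0-s)^2\le F(s)\le C(\beta_0-s)^2\quad\text{in }[0,\beta_0].
\end{equation}
Extend $F$ by constants outside $[0,\beta_0]$. This is a $C^1$ function. For $z\in\Z^N$ and $R$ large, let $\psi_z$ minimize
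\[
\int_{\Omega\cap B(z,R)}\Big(\frac12|\nabla\psi|^2+F(\psi)\Big)
\]
among the functions $\psi\in H^1(\Omega)$ which vanish outside $B(z,R)$. By truncation we may take $0\le\psi_z\le\beta_0$. Test the Euler-Lagrange equation with $\varphi\min(\psi_z/k,1)$, where $\varphi\ge0$ is smooth, and let $k\downarrow0$. This gives
\begin{equation}\label{sub}
-\Delta\psi_z\le g(\psi_z)\le f(x,\psi_z)-\sigma\psi_z
\end{equation}
weakly in the whole of $\Omega$, with the Neumann inequality on $\partial\Omega$.

Let $\mathcal E(r)$ be the energy of $\psi_z$ in $\Omega\cap B(z,r)$. Comparison with $0$ gives $\mathcal E(R)\le CR^N$. For $r\le R-1$, compare $\psi_z$ with $\psi_z+\chi(\beta_0-\psi_z)$, where $\chi$ is a $1$-Lipschitz cut-off equal to $1$ in $B(z,r)$ and to $0$ outside $B(z,r+1)$. By \eqref{quad} we get $\mathcal E(r)\le C(\mathcal E(r+1)-\mathcal E(r))$, that is, $\mathcal E(r)\le\frac{C}{C+1}\mathcal E(r+1)$. Hence $\mathcal E(\sqrt N+1)\to0$ as $R\to+\infty$, uniformly in $z$ and in the medium. Since $|\Delta\psi_z|\le C(\beta_0-\psi_z)$ in $\Omega\cap B(z,R)$, local boundedness allows us to fix $R$ so that $\psi_z\ge1-\eta_0$ in $B(z,\sqrt N)$.

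{\it Step 2: proof of \eqref{Ut}.} Let $U$ be the solution with
\[
U(0,\cdot)=\sup\{\psi_z:\ z\in\Z^N,\ z\cdot e\le b+\sqrt N\}.
\]
It has the required initial values, with $R_0=R+\sqrt N$. For small $h>0$, put $k=\sigma/(1+2Mh)$. By \eqref{sub}, the function $(1+kt)\psi_z$ is a sub-solution for $0<t\le h$. Therefore $U(h,\cdot)\ge(1+kh)U(0,\cdot)$. With $e^{t\Delta}$ denoting the Neumann heat semigroup, it follows that
\[
U(t+h,\cdot)-U(t,\cdot)\ge kh\,e^{-Mt}e^{t\Delta}U(0,\cdot)\ge kh\,e^{-2Mt}U(t,\cdot).
\]
Dividing by $h$ and letting $h\to0$ gives \eqref{Ut}.
\end{proof}

\subsection{Subexponential stability of the time-increasing solutions}

Let $U$ be any of the solutions of Lemma~\ref{incr}, and write $w=U_t$ and $V=f_s(x,U)$. Then
\[
w_t=\Delta w+Vw\ \text{ in }\Omega,\qquad w_\nu=0\ \text{ on }\partial\Omega,\qquad |V|\le M,
\]
and $0\le w\le C_1$ for $t\ge1$. We first show that $U$ cannot move slowly at a place where it is linearly unstable.

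\begin{lemma}\label{unst}
For all $\eps,R>0$ there is $\kappa>0$ with the following property. Let $t\ge2$, let $P$ be a connected component of the intersection of $\Omega$ with a ball of radius $R$, and let $\zeta\in H^1(\Omega)$ vanish outside $P$. If
\begin{equation}\label{form}
\int_\Omega\zeta^2=1\quad\text{and}\quad\int_\Omega\big(V(t,\cdot)\zeta^2-|\nabla\zeta|^2\big)\ge\eps,
\end{equation}
then $\inf_Pw(t,\cdot)>\kappa$.
\end{lemma}

\begin{proof}
By \eqref{form} and \eqref{eta0}, one has $\sup_PU(t,\cdot)>\eta_0$. So $U$, and then $w$ by \eqref{Ut}, are positive on $\overline P$ at all positive times. Choose $\varrho\in(0,\eta_0/2)$ with $M\varrho^\gamma\le\eps/2$, and set $h=\min(1/4,\varrho/(4C_1))$.

Since $P$ is connected and has diameter at most $2R$, any two of its points are joined by a chain of boundedly many points of $P$ with consecutive distances much smaller than $\rho_0$. The Harnack inequality thus provides $C_H=C_H(R,h)$ such that
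\begin{equation}\label{harnack}
\sup_Pw(\tau,\cdot)\le C_H\inf_Pw(\tau+h,\cdot)\quad\text{for all }\tau\ge1 .
\end{equation}
Let $t_1$ be the smallest $\tau\in[1,t]$ such that $U(t,\cdot)-U(\tau,\cdot)\le\varrho$ in $P$. Note that $t_1\le t-2h$. Define $G(\tau)=\int_\Omega\zeta^2\log w(\tau,\cdot)$. For $\tau\in[t_1,t]$, an integration by parts gives
\[
G'=\int_\Omega\big(\zeta^2|\nabla\log w|^2-2\zeta\nabla\zeta\cdot\nabla\log w+V\zeta^2\big)\ge\int_\Omega\big(V\zeta^2-|\nabla\zeta|^2\big)\ge\frac\eps2 .
\]
Put $\underline w=\inf_Pw(t,\cdot)$. Since $\inf_Pw\le e^G\le\sup_Pw$ at each time, two applications of \eqref{harnack} show that, for $t_1\le\tau\le t-2h$,
\begin{equation}\label{back}
\sup_Pw(\tau,\cdot)\le C_He^{G(\tau+h)}\le C_He^{G(t-h)}e^{-\eps(t-2h-\tau)/2}\le C_H^2\,\underline w\,e^{-\eps(t-2h-\tau)/2}.
\end{equation}
If $t_1>1$, integrating \eqref{back} yields
\[
\varrho=\sup_P\big(U(t,\cdot)-U(t_1,\cdot)\big)\le\frac{2C_H^2\underline w}{\eps}+2hC_1\le\frac{2C_H^2\underline w}{\eps}+\frac\varrho2 .
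\]
If $t_1=1$, then $\sup_PU(1,\cdot)\ge\eta_0/2$, and \eqref{Ut} and \eqref{back} give $\sigma e^{-2M}\eta_0/2\le C_H^2\underline w$. In both cases $\underline w$ is bounded from below by a positive constant depending only on $\eps$ and $R$.
\end{proof}

\begin{proposition}\label{stab}
For every $\eps>0$ there is $C_\eps$ such that, if $t_0\ge2$, $\rho>0$ and $v$ is a solution of \eqref{eq} with $v(t_0,\cdot)\le U(t_0,\cdot)+\rho$, then
\[
v(t,\cdot)\le U(t,\cdot)+C_\eps\,\rho\,e^{2\eps(t-t_0)}\quad\text{for all }t\ge t_0 .
\]
\end{proposition}

\begin{proof}
{\it Step 1: a modified potential.} Take smooth functions $\chi_j$, compactly supported in balls $B_j$ of radius $R=R(\eps)$ forming a locally finite cover of $\R^N$, with $\sum\chi_j^2=1$ and $\sum|\nabla\chi_j|^2\le\eps/4$. Let $\kappa$ be given by Lemma~\ref{unst} for $\eps/4$ and $R$, and set $\widetilde V=V-M\mathbf 1_{\{w>\kappa\}}$. We claim that
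\begin{equation}\label{spec}
\int_\Omega\big(\widetilde V(t,\cdot)\zeta^2-|\nabla\zeta|^2\big)\le\frac\eps2\int_\Omega\zeta^2\quad\text{for all }t\ge2\text{ and }\zeta\in H^1(\Omega).
\end{equation}
By the usual localization formula
\[
\int_\Omega|\nabla\zeta|^2=\sum_j\int_\Omega|\nabla(\chi_j\zeta)|^2-\int_\Omega\zeta^2\sum_j|\nabla\chi_j|^2,
\]
it suffices to prove \eqref{spec}, with $\eps/4$ instead of $\eps/2$, for the restriction of $\chi_j\zeta$ to a component $P$ of $\Omega\cap B_j$, extended by $0$. If $\inf_Pw(t,\cdot)>\kappa$, then $\widetilde V(t,\cdot)\le0$ in $P$. Otherwise the inequality follows from Lemma~\ref{unst}, since $\widetilde V\le V$.

{\it Step 2: a super-solution of the linearized equation.} Let $Y$ solve
\[
Y_t=\Delta Y+(\widetilde V-\eps)Y+2M+\eps\quad(t>2),\qquad Y_\nu=0\text{ on }\partial\Omega,\qquad Y(2,\cdot)=1 .
\]
Then $Y\ge1$, because $\widetilde V\ge-2M$. Given $x_0$, let $\varpi(x)=\exp(-\sqrt\eps\,|x-x_0|/2)$ and $I(t)=\int_\Omega Y^2\varpi^2$. Since $\nabla Y\cdot\nabla(Y\varpi^2)=|\nabla(Y\varpi)|^2-\frac\eps4Y^2\varpi^2$, inequality \eqref{spec} gives
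\[
\tfrac12I'\le-\tfrac\eps4I+C\sqrt I .
\]
So $I$ is bounded, uniformly in $x_0$, and local boundedness gives $Y\le C_2$, where $C_2$ depends only on $\eps$. The function $\Psi=Y+MC_2(\eps\kappa)^{-1}w$ satisfies $1\le\Psi\le C_3=C_3(\eps)$, $\Psi_\nu=0$, and
\[
\Psi_t-\Delta\Psi-V\Psi+\eps\Psi\ge-MY\mathbf 1_{\{w>\kappa\}}+MC_2\,w/\kappa\ge0 .
\]

{\it Step 3: conclusion.} For $s\ge0$ one has $f(x,U+s)-f(x,U)\le(V+Ms^\gamma)s$. Hence $U+\rho e^{2\eps(t-t_0)}\Psi$ is a super-solution of \eqref{eq} as long as $M(C_3\rho e^{2\eps(t-t_0)})^\gamma\le\eps$, and it lies above $v$ during that time. Afterwards the desired inequality is trivial if $C_\eps$ is large enough, because $v-U\le1$.
\end{proof}

\section{Definition and characterization of the speed}\label{sec3}

In this section the direction $e$ is fixed, $x^\perp=x-(x\cdot e)e$, and $D=2K+2$.

\subsection{Screened points and backward paths}

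For $y\in\R^N$ and $a,T>0$, consider the half-cylinder
\[
Z(y,a,T)=\big\{x\in\R^N:\ (x-y)\cdot e>-aT,\ |x^\perp-y^\perp|<2KT\big\}.
\]

\begin{definition}
A point $y\in\R^N$ is \emph{$(a,T)$-screened} in an admissible medium if every solution $u$ with $u(0,\cdot)\le\eta_0$ in $Z(y,a,T)$ satisfies $u(T,\cdot)\le\eta_0$ on the half-line $y+[0,+\infty)e$.

For $z\in\Z^N$ and $\delta\in(0,1]$, the event $E(z,a,\delta,T)$ is the set of media $\m$ with the following property: all points of $B(z,\delta T)$ are $(a,T)$-screened in every admissible medium which coincides with $\m$ in the slab
\[
\Sigma(z,T)=\{x\in\R^N:\ |(x-z)\cdot e|<DT\}.
\]
\end{definition}

This event depends only on the restriction of $\m$ to $\Sigma(z,T)$,\footnote{It is measurable. The admissible media form a compact metric space for the local convergence, solutions depend continuously on the medium, and it is enough to test the initial condition equal to $\eta_0$ in $Z(y,a,T)$ and to $1$ elsewhere. So the complement of the event is a countable union of compact sets.} it increases with $a$, and its probability does not depend on $z$. By Lemma~\ref{local}\,(ii) there is $S_0>0$ such that
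\begin{equation}\label{univ}
\text{in every admissible medium, every point is $(2K,T)$-screened for all $T\ge S_0$.}
\end{equation}
We can now define the speed:
\begin{equation}\label{defc}
c(e)=\inf\Big\{a>0:\ \limsup_{T\to+\infty}\PP\big(E(0,a,1,T)\big)=1\Big\}\in[0,2K].
\end{equation}

A \emph{descending path of depth $\ell$} is a Lipschitz map $\xi:[0,\ell]\to\R^N$ such that $\xi(s)\cdot e=\xi(0)\cdot e-s$ for all $s$.

\begin{lemma}\label{backward}
Let $a_*\in(0,2K]$ and $\tau_*\ge S_0$. In an admissible medium, assign to each point $y'\in\R^N$ a pair $(a',\tau)\in[a_*,+\infty)\times[S_0,\tau_*]$, called its move, such that $y'$ is $(a',\tau)$-screened. Assume that $T\ge S_0$ and that $y$ is not $(a,T)$-screened. Then there is a polygonal descending path starting from $y$, of depth at least $aT$ and with Lipschitz constant at most $1+2K/a_*$, such that:
\begin{itemize}
\item each edge but the last has depth $a'\tau$, where $(a',\tau)$ is the move of its first vertex, and the sum of these durations $\tau$ is at most $T$;
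\item the last edge has depth at most $2K(\tau_*+S_0)$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $u$ be a solution showing that $y$ is not screened. Say that $(t,y')$ is reached if $u(t,\cdot)>\eta_0$ somewhere on $y'+[0,+\infty)e$. Suppose that $(t,y')$ is reached and that $y'$ is $(a',\tau)$-screened, with $\tau\le t$. Then $u(t-\tau,\cdot)>\eta_0$ at some point of $Z(y',a',\tau)$. Projecting this point on the base of the half-cylinder, we obtain a reached pair $(t-\tau,y'')$ with
\[
y''\cdot e=y'\cdot e-a'\tau,\qquad|(y''-y')^\perp|<2K\tau .
\]
Start from the reached pair $(T,y)$ and apply the assigned moves as long as the remaining time is at least $\tau_*+S_0$. The remaining time then lies in $[S_0,\tau_*+S_0)$, and we use it up with one move given by \eqref{univ}. We arrive at a reached pair $(0,y_*)$ with $|(y_*-y)^\perp|<2KT$. Since $u(0,\cdot)\le\eta_0$ in $Z(y,a,T)$, necessarily $y_*\cdot e\le y\cdot e-aT$. The polygonal line through the successive points is the required path.
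\end{proof}

\subsection{Lipschitz paths in random sets}

Fix $\Lambda\ge1$, and let $\Pi_\ell$ be the set of $\Lambda$-Lipschitz descending paths of depth $\ell$ with $|\xi(0)|\le\Lambda\ell$. For a scale $L>0$, consider events $F_L(z)$, $z\in\Z^N$, such that $F_L(z)$ depends only on the medium in $\Sigma(z,L)$. Define the random sets
\[
\cG_L(r)=\bigcup\big\{B(z,rL):\ z\in\Z^N,\ F_L(z)\text{ holds}\big\}.
\]
The first part of the next lemma is the classical counting argument. The second part says that events of fixed positive probability cannot be avoided either, provided that enough scales are used. Bars denote the Lebesgue measure.

\begin{lemma}\label{paths}
{\rm(i)} For every $\eps\in(0,1)$ there is $p=p(\eps,\Lambda)>0$ with the following property. If $L$ is large and $\PP(F_L(z))\ge1-p$ for all $z$, then, outside an event of probability at most $Ce^{-\ell/C}$,
\[
\big|\{s\in[0,\ell]:\ \xi(s)\notin\cG_L(1/2)\}\big|\le\eps\ell\quad\text{for all }\xi\in\Pi_\ell .
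\]

{\rm(ii)} For all $\delta,q\in(0,1]$ there is $\varphi=\varphi(\delta,q,\Lambda)>0$ with the following property. Assume that $\PP(F_L(z))\ge q$ for all $z$ and all $L$ in an unbounded set $\cL$. Then there is a finite set $\cL_0\subset\cL$, whose minimum can be taken arbitrarily large, such that, outside an event of probability at most $Ce^{-\ell/C}$,
\[
\Big|\Big\{s\in[0,\ell]:\ \xi(s)\in\bigcup_{L\in\cL_0}\cG_L(\delta/2)\Big\}\Big|\ge\varphi\ell\quad\text{for all }\xi\in\Pi_\ell .
\]

In both parts, $C$ may depend on the scales but not on $\ell$.
\end{lemma}

\begin{proof}
We may assume that $\ell$ is large and that all scales are large, in particular larger than $r_0$. By \eqref{law}, events $F_L(z_i)$ are mutually independent if the numbers $z_i\cdot e$ are at least $(2D+1)L$ apart.

To \emph{round} a point at a large scale $h$ means to replace it by a nearest point of $\lfloor h/\sqrt N\rfloor\Z^N$. This moves it by at most $h/2$. For integers $m,J\ge1$, the number of sequences obtained by rounding $\xi(0),\xi(mh),\dots,\xi(Jmh)$, as $\xi$ ranges over $\Pi_\ell$, is at most
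\begin{equation}\label{count}
C\ell^N(Qm)^{NJ},
\end{equation}
where $Q$ depends only on $\Lambda$ and $N$.

{\it Step 1: proof of {\rm(i)}.} Let $h=L/(4\Lambda)$ and $J=\lfloor\ell/h\rfloor$, and let $z_i$ be the rounding of $\xi(ih)$. If $F_L(z_i)$ holds, then $\xi([ih,(i+1)h])\subset\cG_L(1/2)$. Choose an integer $m_0$, depending only on $\Lambda$ and $D$, with $(m_0-1)h\ge(2D+1)L$. For a fixed sequence $(z_i)$, the events whose indices are congruent modulo $m_0$ are independent. So the probability that at least $\eps J/2$ of the events $F_L(z_i)$, $0\le i<J$, fail is at most $2^Jp^{\eps J/(2m_0)}$. We choose $p$ such that $2Q^Np^{\eps/(2m_0)}\le1/2$, and we conclude by summing over the sequences counted in \eqref{count} with $m=1$.

{\it Step 2: choice of the scales in {\rm(ii)}.} For $L\in\cL$, let $h(L)$ be the power of $2$ such that
\[
\frac{\delta L}{16\Lambda}<h(L)\le\frac{\delta L}{8\Lambda}.
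\]
Choose powers of two $m_0$ and then $m\ge m_0$ such that
\begin{equation}\label{m}
\frac{(m_0-2)\delta}{16\Lambda}\ge2D+1,\qquad 2(Qm)^N\exp\Big(-\frac{q^2m}{4m_0}\Big)\le\frac12 .
\end{equation}
Let $n=4m^2$, and let $\cL_0$ consist of scales $L_1<\dots<L_n$ in $\cL$ for which $h_j=h(L_j)$ satisfies $h_{j+1}\ge mh_j$. We restrict the paths to a depth which is a multiple of $mh_n$ and is at least $\ell/2$, and we still call it $\ell$. It is enough to obtain the lower bound $q\ell/(4m_0)$ for this new depth, and to take $\varphi=q/(8m_0)$.

{\it Step 3: every path is nearly straight at one of the scales.} Let $\xi_h$ be the piecewise affine interpolation of $\xi$ with mesh $h$. Its derivative is the average of $\xi'$ over the intervals of the mesh. Since the meshes $h_1,mh_1,h_2,mh_2,\dots$ are nested, the functions $\xi'_{h_j}-\xi'_{mh_j}$ are orthogonal in $L^2(0,\ell)$, and the sum of their squared norms is at most $\Lambda^2\ell$. Hence there is an index $j$, depending on $\xi$, such that $h=h_j$ satisfies
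\[
\int_0^\ell|\xi'_h-\xi'_{mh}|\le\frac{\Lambda\ell}{\sqrt n}=\frac{\Lambda\ell}{2m}.
\]
Divide $[0,\ell)$ into $J=\ell/(mh)$ blocks of length $mh$. On at least half of them, the integral of $|\xi'_h-\xi'_{mh}|$ is at most $\Lambda h$. We call these blocks straight. Since $\xi_h=\xi_{mh}$ at the ends of each block,
\begin{equation}\label{straight}
|\xi(ih)-\xi_{mh}(ih)|\le\Lambda h\quad\text{whenever $i$ is an integer and $ih$ lies in a straight block.}
\end{equation}

{\it Step 4: counting at that scale.} Fix $j$, and write $L=L_j$ and $h=h_j$. Let $\widetilde\xi$ be the polygonal line through the roundings of $\xi(0),\xi(mh),\dots,\xi(\ell)$. For each multiple $i$ of $m_0$ with $0\le ih<\ell$, let $z_i$ be the rounding of $\widetilde\xi(ih)$. These test points depend only on $\widetilde\xi$, each block carries $m/m_0$ of them, and
\begin{equation}\label{test}
|z_i-\xi_{mh}(ih)|\le h .
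\end{equation}
By \eqref{test}, the numbers $z_i\cdot e$ are at least $(m_0-2)h\ge(2D+1)L$ apart. So the events $F_L(z_i)$ are independent.

Fix $\widetilde\xi$ and a set of at least $J/2$ blocks. By Hoeffding's inequality, the probability that fewer than $qJm/(4m_0)$ of the corresponding events hold is at most $\exp(-q^2Jm/(4m_0))$. Sum this bound over the at most $2^J$ sets of blocks and over the lines $\widetilde\xi$. By \eqref{count} and \eqref{m}, the result is at most $C\ell^N2^{-J}$. We discard this event for each of the $n$ values of $j$.

Now take any $\xi\in\Pi_\ell$, and the index $j$ given by Step~3. Its straight blocks carry at least $qJm/(4m_0)$ test points $z_i$ for which $F_L(z_i)$ holds. For each of them, \eqref{straight} and \eqref{test} give
\[
|\xi(s)-z_i|\le3\Lambda h<\delta L/2\quad\text{for all }s\in[ih,(i+1)h].
\]
Thus $\xi(s)\in\cG_L(\delta/2)$ on a set of measure at least $qJmh/(4m_0)=q\ell/(4m_0)$.
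\end{proof}

\subsection{The two estimates}

We now show that the probability of screening jumps from $0$ to $1$ at the value $c(e)$.

\begin{proposition}\label{upper}
If $a>c(e)$, then $\PP(E(0,a,1,T))\ge1-Ce^{-T/C}$ for some $C$ and all large $T$.
\end{proposition}

\begin{proof}
By \eqref{univ} we may assume that $a<2K$. By \eqref{defc} there is $a_0\in(0,a)$ such that $\limsup_{T\to+\infty}\PP(E(0,a_0,1,T))=1$. Let $\Lambda=1+2K/a_0$, and let $\eps>0$ satisfy $(1-\eps)a>a_0$. Choose a large scale $T_0\ge S_0$ such that Lemma~\ref{paths}\,(i) applies to the events $F_{T_0}(z)=E(z,a_0,1,T_0)$, with $\eps/(4K\Lambda)$ in place of $\eps$. Put $\ell=aT$ with $T$ large, and assume that $\m$ lies outside the exceptional event of that lemma.

Suppose that some $y\in B(0,T)$ is not $(a,T)$-screened in an admissible medium $\m'$ which coincides with $\m$ in $\Sigma(0,T)$. Apply Lemma~\ref{backward} in $\m'$, with the move $(a_0,T_0)$ at the points of $\cG_{T_0}(1)$ and the move $(2K,T_0)$ elsewhere. Let $\xi$ be the resulting path, restricted to $[0,\ell]$. It belongs to $\Pi_\ell$ and lies in $\{|x\cdot e|\le(2K+1)T\}$. Since $D=2K+2$ and $T$ is large, the sets $\cG_{T_0}(r)$, $r\le1$, are the same for $\m$ and $\m'$ along $\xi$.

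An edge with the move $(2K,T_0)$ has depth $2KT_0$. It starts outside $\cG_{T_0}(1)$, so its initial part of depth $T_0/(2\Lambda)$ lies outside $\cG_{T_0}(1/2)$. Hence such edges occupy a total depth at most $\eps\ell$ in $[0,\ell]$. Along the other edges, apart from the last one, a unit of depth takes the time $1/a_0$. Therefore
\[
T\ge\frac{(1-\eps)aT}{a_0}-O(1),
\]
which is false for large $T$. So $E(0,a,1,T)$ holds.
\end{proof}

\begin{proposition}\label{lower}
If $0<a_1<c(e)$ and $\delta\in(0,1]$, then $\PP(E(0,a_1,\delta,T))\to0$ as $T\to+\infty$.
\end{proposition}

\begin{proof}
Write $c=c(e)$. Assume by contradiction that there are $q>0$ and an unbounded set $\cL$ such that the events $F_L(z)=E(z,a_1,\delta,L)$ have probability at least $q$ for all $L\in\cL$. Denote by $\cG_L$ the associated sets.

{\it Step 1: choice of the parameters.} Let $\Lambda=1+2K/a_1$, and let $\varphi=\varphi(\delta,q,\Lambda)$ be given by Lemma~\ref{paths}\,(ii). Since $a_1<c$, we can choose $\eps\in(0,1)$ and then $a\in(a_1,c)$ such that
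\begin{equation}\label{gain}
\varphi\Big(\frac1{a_1}-\frac1{c+\eps}\Big)+\frac{1-\eps}{c+\eps}>\frac1a .
\end{equation}
By Proposition~\ref{upper}, there is a large scale $T_0\ge S_0$ such that Lemma~\ref{paths}\,(i) applies to the events $E(z,c+\eps,1,T_0)$, with $\eps/(4K\Lambda)$ in place of $\eps$. Denote by $\cG^0(r)$ the associated sets. Finally, take $\cL_0\subset\cL$ from Lemma~\ref{paths}\,(ii) with
\begin{equation}\label{sep}
\frac\delta2\min\cL_0>\Lambda(2K+1)T_0 .
\end{equation}
This order of the choices is possible because $\varphi$ does not depend on the scales.

{\it Step 2: a backward path with three kinds of moves.} Put $\ell=aT$ with $T$ large, and assume that $\m$ lies outside the two exceptional events of Lemma~\ref{paths}. Suppose that some $y\in B(0,T)$ is not $(a,T)$-screened in an admissible medium $\m'$ which coincides with $\m$ in $\Sigma(0,T)$. Apply Lemma~\ref{backward} in $\m'$ with the following rule:
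\begin{enumerate}
\item at a point which belongs to $\cG_L(\delta)$ for some $L\in\cL_0$, use the move $(a_1,L)$ for one such $L$;
\item at any other point of $\cG^0(1)$, use the move $(c+\eps,T_0)$;
\item at the remaining points, use the move $(2K,T_0)$.
\end{enumerate}
As before, the restriction $\xi$ of the path to $[0,\ell]$ belongs to $\Pi_\ell$, and along it all these sets are the same for $\m$ and $\m'$. Let $\ell_1,\ell_2,\ell_3$ be the depths occupied in $[0,\ell]$ by the edges of the three kinds. Then $\ell_1+\ell_2+\ell_3\ge\ell-O(1)$, and $\ell_3\le\eps\ell$ as in the previous proof.

An edge of the second or third kind has length at most $\Lambda(2K+1)T_0$. If it met $\cG_L(\delta/2)$ for some $L\in\cL_0$, its first vertex would lie in $\cG_L(\delta)$ by \eqref{sep}, contrary to the rule. Lemma~\ref{paths}\,(ii) therefore gives $\ell_1\ge\varphi\ell-O(1)$. Adding up the durations, we find
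\[
T\ge\frac{\ell_1}{a_1}+\frac{\ell_2}{c+\eps}
=\ell_1\Big(\frac1{a_1}-\frac1{c+\eps}\Big)+\frac{\ell_1+\ell_2}{c+\eps}
\ge aT\Big[\varphi\Big(\frac1{a_1}-\frac1{c+\eps}\Big)+\frac{1-\eps}{c+\eps}\Big]-O(1).
\]
By \eqref{gain} this is false for large $T$.

We have shown that $\PP(E(0,a,1,T))\to1$. Since $0<a<c$, this contradicts \eqref{defc}.
\end{proof}

\section{Proofs of the main results}\label{sec4}

\subsection{A localized upper bound}

\begin{lemma}\label{locup}
Let $e\in\Sp$. Almost surely, for all $\alpha\in(0,\theta_1)$ and $\eta,\eps,R>0$, the following holds for all large $T$. If $x\in\overline\Omega\cap B(0,RT)$ and $u$ is any solution of \eqref{eq} such that
\begin{equation}\label{half}
u(0,\cdot)\le\alpha\quad\text{in }\big\{x'\in B(x,3KT):\ (x'-x)\cdot e>-(c(e)+\eps)T\big\},
\end{equation}
then $u(T,x)\le\eta$.
\end{lemma}

\begin{proof}
It is enough to treat rational $\eps$. Let $a=c(e)+\eps/2$. By Proposition~\ref{upper}, stationarity and the Borel-Cantelli lemma, almost surely all points of $B(0,n^2)$ are $(a,n)$-screened for all large integers $n$.

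Let $S$ be a large constant, depending on $\alpha$ and $\eta$, and write $T=S+n+S'$ with $n$ an integer and $S'\in[S,S+1)$. Take $x_1\in\overline\Omega\cap B(x,2KS')$. For large $T$, assumption \eqref{half} and Lemma~\ref{local}\,(ii) give $u(S,\cdot)\le\eta_0$ in $Z(x_1,a,n)\cap B(x_1,2Kn)$. Let $\widetilde u$ be the solution whose initial condition is $\min(u(S,\cdot),\eta_0)$ in $Z(x_1,a,n)$ and $u(S,\cdot)$ elsewhere. Then $\widetilde u(n,x_1)\le\eta_0$, because $x_1$ is screened. Since $\widetilde u(0,\cdot)=u(S,\cdot)$ in $B(x_1,2Kn)$, Lemma~\ref{local}\,(i) gives
\[
u(S+n,x_1)\le\eta_0+C_0e^{-Kn}\le2\eta_0<\theta_1 .
\]
This holds for all such $x_1$, and Lemma~\ref{local}\,(ii) yields $u(T,x)\le\eta$.
\end{proof}

\subsection{Proof of Theorem~\ref{th1}}

{\it Step 1: preparation for {\rm(ii)}.} In Steps 1--3 we use only the first condition in \eqref{frontlike}. Write $c=c(e)$ and $U_b=U_{e,b}$. By Lemma~\ref{local}\,(ii), there is $S>0$ such that $u(S,\cdot)\ge\beta_0$ in some half-space $\{x\cdot e\le\mathrm{const}\}$. By Lemma~\ref{incr} and the comparison principle, there is then $R_1>0$, independent of the medium, such that
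\begin{equation}\label{uU}
u(S+\tau,\cdot)\ge U_b(\tau,\cdot)\quad\text{for all }\tau\ge0\text{ and }b\le-R_1 .
\end{equation}
Moving $y$ slightly and decreasing $\delta$, we may assume that $y\cdot e+\delta<c$.

If $c=0$, the ball $B(ty,\delta t)$ is contained in $\{x\cdot e<-R_1\}$ for large $t$. In this ball $u(t,\cdot)\ge1-\eta_0>\alpha$, by \eqref{uU} and \eqref{Ut}. By stationarity, the ball meets $\Omega$ with probability tending to $1$. This proves (ii) when $c=0$.

{\it Step 2: a fast solution, when $c>0$.} Fix $\eps>0$ with $3\eps<\min(1,c,\delta/2)$. By Lemma~\ref{local}\,(ii) there is $S'>0$ such that
\begin{equation}\label{Sprime}
u(t,\cdot)\le\alpha\text{ in }B(x,2KS')\quad\Longrightarrow\quad u(t+S',x)<\eta_0/2 .
\end{equation}
Let $T=t+S'-S$, and let $z\in\Z^N$ be a lattice point nearest to $ty$. By Propositions~\ref{upper} and~\ref{lower}, with probability tending to $1$ as $t\to+\infty$,
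\[
E(z,c+\eps,1,T)\ \text{ holds}\qquad\text{and}\qquad E(z,c-\eps,\eps,T)\ \text{ fails}.
\]
We work on this event. There are an admissible medium $\m'$ coinciding with $\m$ in $\Sigma(z,T)$, a point $y'\in B(z,\eps T)$, a solution $u'$ in $\m'$ and a point $x\in y'+[0,+\infty)e$ such that
\[
u'(0,\cdot)\le\eta_0\ \text{ in }Z(y',c-\eps,T),\qquad u'(T,x)>\eta_0 .
\]
Observe that $Z(y',c-\eps,T)=Z(y'+2\eps Te,c+\eps,T)$. The point $y'+2\eps Te$ lies in $B(z,T)$, so it is $(c+\eps,T)$-screened in $\m'$. Hence $(x-y')\cdot e<2\eps T$, and $x\in B(z,3\eps T)$. In particular $x\in\overline\Omega$, and the two media coincide in $B(x,2KT)$.

Put $b'=y'\cdot e-(c-\eps)T$. Let $v$ be the solution in the medium $\m$ whose initial condition is $1$ in the half-space $\{x'\cdot e\le b'\}$ and $\eta_0$ elsewhere. Then $u'(0,\cdot)\le v(0,\cdot)$ in $B(x,2KT)$, and Lemma~\ref{local}\,(i) gives
\begin{equation}\label{vT}
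v(T,x)\ge\eta_0-C_0e^{-KT}.
\end{equation}

{\it Step 3: comparison with $u$.} Let $b=b'+\eps T$, $t_0=\eps T/(4K)$ and $\mu=\mu(\eta_0,1-\eta_0)$. By Lemma~\ref{local}\,(ii),
\[
v(t_0,x')\le C_0e^{-\mu t_0}\ \text{ if }x'\cdot e\ge b'+2Kt_0,\qquad U_b(t_0,x')\ge1-C_0e^{-\mu t_0}\ \text{ otherwise}.
\]
Thus $v(t_0,\cdot)\le U_b(t_0,\cdot)+C_0e^{-\mu t_0}$ in $\overline\Omega$. We apply Proposition~\ref{stab} with the parameter $\mu\eps/(16K)$, and obtain
\[
v(T,\cdot)\le U_b(T,\cdot)+Ce^{-\mu t_0/2},
\]
with $C$ independent of $t$ and of the medium. With \eqref{vT}, this gives $U_b(T,x)\ge\eta_0/2$ for large $t$. Moreover,
\[
b\le(y\cdot e-c+3\eps)\,t+O(1)\le-R_1
\]
for large $t$. So \eqref{uU} yields $u(t+S',x)\ge\eta_0/2$. By \eqref{Sprime}, the function $u(t,\cdot)$ exceeds $\alpha$ at some point of $B(x,2KS')$. This ball is contained in $B(ty,\delta t)$ for large $t$, and (ii) is proved.

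{\it Step 4: Lipschitz continuity of $c$.} Let $e,e'\in\Sp$ and $\eps>0$, and let $u$ start from the indicator function of $\{x\cdot e\le0\}$. By (ii), with probability tending to $1$ there is $x\in B(c(e)te,\eps t)$ with $u(t,x)\ge\eta_0$. By Lemma~\ref{locup} in the direction $e'$, with probability tending to $1$ there is then $x'\in B(x,3Kt)$ with $x'\cdot e\le0$ and $(x-x')\cdot e'<(c(e')+\eps)t$. Hence
\[
(c(e)-\eps)t\le(x-x')\cdot e\le(c(e')+\eps)t+3K|e-e'|\,t .
\]
Letting $\eps\to0$ and exchanging $e$ and $e'$, we get $|c(e)-c(e')|\le3K|e-e'|$.

{\it Step 5: proof of {\rm(i)}.} If $|e-e'|\le\eps/(12K)$, then Step~4 shows that \eqref{half} for $(e,\eps)$ implies \eqref{half} for $(e',\eps/2)$. Apply Lemma~\ref{locup} to a countable dense set of directions, and extract a finite net for each $\eps$. It follows that
\begin{equation}\label{alldir}
\text{almost surely, the conclusion of Lemma~\ref{locup} holds uniformly in }e\in\Sp .
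\end{equation}
Let $a>c(e)$ and $\eps=(a-c(e))/2$. If $x\cdot e\ge at$, the set in \eqref{half}, with $T=t$, is contained in $\{x'\cdot e>\eps t\}$. By \eqref{frontlike}, on this half-space $u_0$ is bounded by some fixed $\alpha<\theta_1$ when $t$ is large. Now (i) follows from \eqref{alldir}, since $\eta>0$ is arbitrary.\qed

\subsection{Proof of Theorem~\ref{th2}}

{\it Step 1: the lower bound.} If $y$ is not in the interior of $\cC^\sharp$, then $y\cdot e\le c(e)$ for some $e\in\cN$, because $\cN$ is compact and $c$ is continuous. Since $\dist(x,\cC)\ge-x\cdot e$, the first condition in \eqref{frontlike} holds in this direction. Steps 1--3 of the previous proof give the conclusion.

{\it Step 2: a shrinking convex set.} We work on the event \eqref{alldir}. Let $y$ be in the interior of $\cC^\sharp$, so that $y\cdot e\ge c(e)+3\eps$ for some $\eps>0$ and all $e\in\cN$. Choose $p\in\R^N$ and $r>0$ with $|p|\le\eps$ and $B(p,2r)\subset\cC$. For $s>0$ set
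\[
\cK_s=\big\{x\in\R^N:\ (x-p)\cdot e\ge s\,(c(e)+2\eps)\text{ for all }e\in\cN\big\}.
\]
This set is closed and convex. One has $y\in\cK_1$, $\cK_s\subset p+\cC$ and $\cK_s+\cC\subset\cK_s$. Let $s_0=\min(1/2,r/(8K))$ and $\eta\in(0,\theta_1)$. For a given $t$, say that $(s,x)$ is \emph{active} if $tx\in\overline\Omega$ and $u(st,tx)>\eta$. By compactness, it suffices to show that for large $t$ there is no active pair $(1,x)$ with $x\in B(y,r)$.

We claim that there is $h\in(0,s_0)$ such that the following holds for large $t$. If $(s,x)$ is active, with $s_0+h\le s\le1$, $|x-y|\le r+3K$ and $d:=\dist(x,\cK_s)\le r$, then there is an active pair $(s-h,x')$ with
\[
|x'-x|<3Kh,\qquad\dist(x',\cK_{s-h})\le r .
\]

Let $\pi$ be the projection of $x$ on $\cK_s$, and let $\pi'=\pi-(h/s)(\pi-p)\in\cK_{s-h}$. If $d>0$, put $e=(\pi-x)/d$. It is an inner normal to $\cK_s$, so it belongs to $\cN$ because $\cK_s+\cC\subset\cK_s$. If $d=0$, take any $e\in\cN$. In both cases $(\pi-\pi')\cdot e\ge(c(e)+2\eps)h$. By \eqref{alldir} with $T=ht$ and $\alpha=\eta$, there is an active pair $(s-h,x')$ such that $|x'-x|<3Kh$ and $(x'-x)\cdot e>-(c(e)+\eps)h$. Thus
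\[
x'-\pi'=-d\,e+\omega,\qquad\text{where }\ \omega\cdot e\ge\eps h\ \text{ and }\ |\omega|\le Ch,
\]
with $C$ independent of $h$, $s$, $x$ and $t$. If $d\le r/2$, then $|x'-\pi'|\le r/2+Ch$. If $d>r/2$, then $|x'-\pi'|^2\le d^2-r\eps h+C^2h^2$. In both cases $|x'-\pi'|\le r$ if $h$ is small, and the claim is proved.

{\it Step 3: conclusion.} Suppose that $(1,x)$ is active for some $x\in B(y,r)$ and some large $t$. We iterate the claim at most $1/h$ times, so that all points stay in $B(y,r+3K)$. We end with an active pair $(s,x_*)$ such that $s_0\le s<2s_0$ and $\dist(x_*,p+\cC)\le r$. Then $B(x_*,r)\subset\cC$, while $2Ks\le r/2$. So every point of $B(tx_*,2Kst)$ is at distance at least $rt/2$ from $\R^N\setminus\cC$, and $u_0$ is bounded there by a fixed constant smaller than $\theta_1$. Lemma~\ref{local}\,(ii) gives $u(st,tx_*)\le C_0e^{-\mu s_0t}<\eta$ for large $t$. This contradiction completes the proof.\qed

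\end{document}
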